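\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Attractive determinantal diffusions]{Propagation of chaos for attractive
determinantal diffusions and K\"ahler-Einstein metrics on Fano manifolds}
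\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berman and \"Onnheim conjectured that, on a Fano manifold, the stochastic gradient
flow of the logarithm of the Slater determinant has a deterministic many-particle
limit, namely the Wasserstein gradient flow of the K-energy. We prove this in every
dimension, for smooth positive initial densities. The result holds on any polarized
manifold and for any strength of the attraction, as long as the limiting equation has
a smooth solution. This equation is a Keller-Segel system in which the complex
Monge-Amp\`ere equation replaces the Poisson equation. We show that its solutions are
global whenever the strength is at most the $\delta$-invariant of the polarization,
and that this bound is sharp on toric manifolds. Thus chaos propagates for all time
on a K-semistable Fano manifold. For a background metric with maximal symmetry, the
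flow converges precisely when the manifold is K-polystable. In the K-stable case the
particles reach the K\"ahler-Einstein volume form and stay close to it for
exponentially long times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Berman's probabilistic approach to K\"ahler-Einstein metrics \cite{Be2}, a Fano
manifold $X$ is equipped with canonical measures on the products $X^N$, given by
negative powers of Slater determinants. The K\"ahler-Einstein volume form is expected
to emerge from them as $N\to\infty$. Berman and \"Onnheim \cite{BO} proposed a dynamic
version of this approach, in which $N$ Brownian particles follow the gradient of the
logarithm of the determinant. They found the large $N$ limit of a real model, where
the determinant is replaced by a permanent. They conjectured that the complex system
converges in the same way to a drift-diffusion equation coupled to the complex
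Monge-Amp\`ere equation \cite[Section 4.3]{BO} (see also \cite{Be1}).

The logarithm of the permanent is convex and Lipschitz, and the proof in \cite{BO}
rests on these two properties. The logarithm of the determinant has neither. It equals
$-\infty$ on a hypersurface, towards which the particles are attracted. When $X$ is the
Riemann sphere it is a sum of pair interactions, and one obtains the Keller-Segel
particle system. In higher dimension there is no such decomposition.

In this paper we prove the conjecture for smooth positive initial densities, up to the
blow-up time of the limiting equation. We then relate the blow-up time and the large
time behaviour to K-stability.

\subsection{Propagation of chaos}

Let $X$ be a compact connected complex manifold of dimension $n$, and let $L$ be an
ample line bundle with a Hermitian metric whose curvature $\omega\in c_1(L)$ is a
K\"ahler form. Fix any K\"ahler metric $g$ and a smooth volume form $dV$ of unit mass.
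Gradients are taken with respect to $g$ and divergences with respect to $dV$, and
$\Delta:=\dv\nabla$. Let $s_1,\dots,s_N$ be an $L^2(dV)$-orthonormal basis of
$H^0(X,kL)$, so that $N=N_k\to\infty$ as $k\to\infty$. Given $\gamma>0$, set
\[
U(x_1,\dots,x_N):=\frac1k\log\|\det(s_i(x_j))\|^2,\qquad
\pi_N:=e^{-\gamma U}dV^{\otimes N}.
\]
The particle system is the $\pi_N$-symmetric diffusion
\begin{equation}\label{sde}
dx_i=-\gamma\nabla_iU\,dt+\nabla\log\frac{dV}{dV_g}(x_i)\,dt+\sqrt2\,dB_i,
\end{equation}
where the $B_i$ are independent Brownian motions on $(X,g)$. The particles may reach
the zero set of the determinant, so we define the process by its Dirichlet form
(Section \ref{sec:process}). It lives until the \emph{collapse time} $\zeta_N$, when it
leaves the open set on which $\pi_N$ is locally finite. We write
$\delta_N(t):=\frac1N\sum\delta_{x_i(t)}$ for the empirical measure and $d$ for the
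$L^1$-Wasserstein distance on the space $\cP(X)$ of probability measures.

With $\MA(\phi):=(\omega+dd^c\phi)^n/\int\omega^n$, the limiting equation is
\begin{equation}\label{pde}
\frac{\partial\rho_t}{\partial t}=\Delta\rho_t+\gamma\dv(\rho_t\nabla\phi_t),
\qquad \MA(\phi_t)=\mu_t:=\rho_t\,dV,
\end{equation}
where $\omega+dd^c\phi_t>0$ and $\int\phi_t\,dV=0$. It is formally the Wasserstein
gradient flow of the free energy $F=H-\gamma E$, where $H$ is the entropy and $E$ the
pluricomplex energy. Throughout, $\rho_0$ is a smooth positive probability density.
There is then a unique maximal smooth positive solution, defined on an interval
$[0,T_*)$ (Section \ref{sec:criterion}).

\begin{thm}\label{thm:chaos}
Let $\gamma>0$ be arbitrary, and start \eqref{sde} from independent points with law
$\mu_0$. For every $T<T_*$ and $\eps>0$,
\[
\lim_{N\to\infty}\PP\Big(\zeta_N>T\ \text{ and }\
\sup_{t\le T}d(\delta_N(t),\mu_t)\le\eps\Big)=1 .
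\]
\end{thm}

By symmetry, the joint law of any $j$ particles at time $t$ then tends to
$\mu_t^{\otimes j}$. No stability assumption is made. In particular $\pi_N$ may have
infinite mass. The static conjecture on when this mass is finite
(see \cite[Conjecture 15]{XZ}) is neither used nor addressed here.

\subsubsection{Idea of the proof and comparison with previous results}

We follow the evolution of a \emph{modulated free energy}, a quantity introduced by
Bresch, Jabin and Wang \cite{BJW} for pair interactions. Their argument bounds its time
derivative using a symmetrization in pairs of particles, which is not available here.
Instead we freeze all the particles but one. The remaining particle feels the potential
$\phi^{(1)}=\frac1k\log\|\ell\|^2$, where $\ell$ is the section vanishing at the frozen
points. An integration by parts in the free variable removes the singular gradient of
$\phi^{(1)}$. What is left is a bounded continuous function of $(\delta_N,\phi^{(1)})$,
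whose macroscopic value vanishes to second order at $\mu_t$.

To close the estimate we show that $\phi^{(1)}$ approximately solves the
Monge-Amp\`ere equation with right hand side $\delta_N$, outside a set of
superexponentially small measure. We also show that $e^{-pU}$ is integrable, for any
$p$, over the configurations whose empirical measure is close enough to a given volume
form. Both proofs build the determinant one row at a time, as is customary for random
matrices \cite{TV}. The averaging operator we use is a substitute for Demailly's
Bergman approximation, in the spirit of its use in \cite{Zh}.

The results of \cite{BO,BO2} require convexity. For the Keller-Segel particle system,
convergence along subsequences was proved by Fournier and Jourdain \cite{FJ} for weak
attraction and by Tardy \cite{Ta} up to the critical value. Quantitative subcritical
results are in \cite{BJW,CRS}. Nguyen and Serfaty \cite{NS} treat deterministic planar
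logarithmic attraction up to blow-up. All these works on singular attraction concern
pair interactions, and the point of Theorem \ref{thm:chaos} is the case $n\ge2$. For
the equilibrium theory with repulsive interaction see \cite{Be3}.

\subsection{Applications to K\"ahler-Einstein metrics}

Theorem \ref{thm:chaos} raises the question of when $T_*=\infty$. For the Keller-Segel
equation the answer is given by the critical mass $8\pi$ (see \cite{BDP}). In higher
dimension this role is played by the invariant $\delta(L)$ of Fujita-Odaka and
Blum-Jonsson \cite{FO,BJ}.

\begin{thm}\label{thm:pde}
\begin{enumerate}
\item There is $\eps_0>0$, independent of $\rho_0$, with the following property. If
every $L^1$-limit point of $\phi_t$ as $t\to T_*$ has all its Lelong numbers less than
$\eps_0$, then $T_*=\infty$ and $\log\rho_t$ is bounded in every $C^l(X)$, uniformly in
$t$. This is the case if $H(\mu_t)$ stays bounded.
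\item If $\gamma\le\delta(L)$, then $T_*=\infty$ for every $\rho_0$. If
$\gamma<\delta(L)$, the uniform bounds in (1) hold.
\item If $X$ is toric, $g$ is torus invariant and $\gamma>\delta(L)$, then $T_*<\infty$
for some $\rho_0$.
\end{enumerate}
\end{thm}

By the \emph{Fano setting} we mean that $L=-K_X$, that $\gamma=1$, and that the metric
on $L$ is the one defined by $dV$. Then $\pi_N$ is a multiple of the canonical measure
of \cite{Be2}, and \eqref{sde} is the system in the conjecture of \cite{BO}. Moreover,
$F$ is Mabuchi's K-energy up to a constant, and the stationary solutions of \eqref{pde}
are the normalized K\"ahler-Einstein volume forms.

\begin{thm}\label{thm:fano}
In the Fano setting the following holds for every $\rho_0$.
\begin{enumerate}
\item If $X$ is K-semistable, then $T_*=\infty$. If some real holomorphic vector field
with non-zero Futaki invariant is a $g$-gradient, then $T_*<\infty$.
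\item Suppose that $g$ is invariant under a maximal compact subgroup of $\Aut_0(X)$.
Then $X$ is K-polystable if and only if $T_*=\infty$ and $\mu_t$ converges smoothly to
a volume form. The limit is a K\"ahler-Einstein volume form.
\item If $X$ is K-stable, then for every $\eps>0$ there is $c>0$ such that
\[
\lim_{N\to\infty}\PP\Big(\zeta_N>e^{cN}\ \text{ and }\
\sup_{t\le e^{cN}}d(\delta_N(t),\mu_t)\le\eps\Big)=1 .
\]
In particular, $\delta_N(t_N)$ converges in probability to the K\"ahler-Einstein
volume form whenever $t_N\to\infty$ and $\log t_N=o(N)$.
\end{enumerate}
\end{thm}

The assumption on $g$ in (2) is empty when $\Aut(X)$ is finite. On a toric Fano
manifold with invariant $g$, statement (1) and \cite{WZ} show that the solution is
global if and only if the barycenter of the polytope vanishes. A study of \eqref{pde}
was announced in \cite{BO}, but we know of no published account for $n\ge2$.

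\subsection{Organization}

Section \ref{sec:two} contains the setup and the proof of Theorem \ref{thm:chaos}.
Section \ref{sec:three} treats the limiting equation and proves Theorems \ref{thm:pde}
and \ref{thm:fano}. Section \ref{sec:four} lists some questions left open.

\section{General setup and proof of Theorem \ref{thm:chaos}}\label{sec:two}

\subsection{Notation}

We write $\la\mu,u\ra=\int u\,d\mu$ and $\|\cdot\|_p$ for the norm of $L^p(dV)$. The
relative entropy is $H(\mu|\nu)$, and $H(\mu):=H(\mu|dV)$. The \emph{entropy
inequality}
\[
\la\mu,u\ra\le H(\mu|\nu)+\log\la\nu,e^u\ra
\]
holds for every probability measure $\mu$ and finite measure $\nu$. Constants $C,c>0$
do not depend on $N$ or on time.

Let $\PSH$ be the set of $\omega$-psh functions with the $L^1$-topology, and let
$\PSH_0$ be the compact subset where $\int\phi\,dV=0$. We use the following facts, for
which \cite{GZ} is a general reference.

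\begin{itemize}
\item On $\PSH_0$ all the $L^p$-topologies ($p<\infty$) agree, and
$\int e^{\alpha_0|\phi|}dV$ is bounded for some $\alpha_0>0$. For continuous $a$, the
function $\phi\mapsto\sup(\phi-a)$ is continuous (Hartogs' lemma). Every $\phi\in\PSH$
is a decreasing limit of smooth K\"ahler potentials.
\item (Demailly-Koll\'ar \cite{DK}.) If $\phi_j\to\phi$ in $\PSH$ and $e^{-2p\phi}$ is
integrable near a compact set $K$, then $e^{-p\phi_j}\to e^{-p\phi}$ in $L^1$ near $K$.
\item (\cite{BBGZ,BBEGZ}.) Let $\cE$ be the Monge-Amp\`ere energy, that is, the concave
primitive of $\MA$ with $\cE(0)=0$. It is continuous along decreasing sequences. Set
$E(\mu):=\sup_\phi(\cE(\phi)-\la\mu,\phi\ra)$. If $H(\mu)<\infty$, the supremum is
finite and is attained at a unique $\phi_\mu\in\PSH_0$. This function solves
$\MA(\phi_\mu)=\mu$ and has zero Lelong numbers. On the compact sets $\{H\le C\}$ both
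$E(\mu)$ and $\phi_\mu$ depend continuously on $\mu$.
\end{itemize}

We put $F:=H-\gamma E$ where $H$ is finite, and $F:=+\infty$ elsewhere. With
$\xi_t:=\log\rho_t+\gamma\phi_t$, equation \eqref{pde} reads
$\dot\rho_t=\dv(\rho_t\nabla\xi_t)$, and
\begin{equation}\label{diss}
\frac d{dt}F(\mu_t)=\int\xi_t\dot\rho_t\,dV=-\int|\nabla\xi_t|^2d\mu_t .
\end{equation}

On $H^0(X,kL)$ consider the Hermitian forms $q_x(s):=\|s(x)\|^2$ and
$G_a(s):=\int\|s\|^2e^{-ka}dV$. Determinants of forms are computed in the basis
$(s_i)$, so that $e^{kU}=\det\sum_iq_{x_i}$. For a positive definite form $Q$ set
$B_Q(x):=\sup_s q_x(s)/Q(s)$. Then $\frac1k\log B_Q\in\PSH$, and for $c>0$
\begin{equation}\label{rankone}
\det(Q+cq_x)=(1+cB_Q(x))\det Q .
\end{equation}
For continuous $a\in\PSH$, the theorem of Berman and Boucksom \cite{BB} and the
Bernstein-Markov inequality state that
\begin{equation}\label{bb}
\frac1{kN}\log\det G_a\to-\cE(a),\qquad
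e^{-ka(x)}q_x\le e^{o(k)}G_a\quad\text{uniformly in }x .
\end{equation}
Taking the determinant of $\sum e^{-ka(x_i)}q_{x_i}\le Ne^{o(k)}G_a$ gives, uniformly
on $X^N$,
\begin{equation}\label{upper}
U/N\le\la\delta_N,a\ra-\cE(a)+o(1).
\end{equation}

Finally, for almost every configuration, $U$ is $\omega$-psh as a function of $x_i$. We
denote by $\phi^{(i)}\in\PSH_0$ its normalization. It does not depend on $x_i$, and it
equals $\frac1k\log\|\ell_i\|^2$ for a section $\ell_i$ vanishing at all the $x_j$ with
$j\ne i$.

\subsection{The particle system and its forward equation}\label{sec:process}

Let $\Omega_N\subset X^N$ be the open set of full measure on which $\pi_N$ is locally
finite. The density of $\pi_N$ is bounded below, so the form
$\int|\nabla u|^2d\pi_N$ on $C_c^\infty(\Omega_N)$ is closable in $L^2(\pi_N)$. Its
closure is a regular, strongly local Dirichlet form. The associated diffusion
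\cite{FOT} is our definition of \eqref{sde}, and $\zeta_N$ is its lifetime. It solves
\eqref{sde} away from the zeros of the determinant. The same definition is used for
Keller-Segel particles in \cite{FT}.

Let $O\subset X^N$ be a symmetric open set with $\pi_N(O)<\infty$. The closure of
$\int_O|\nabla u|^2d\pi_N$ on $C^\infty(X^N)$ defines a conservative diffusion on
$\overline O$, which we call the \emph{reflected process}. The parts of the two forms
on $O$ both have $C_c^\infty(O)$ as a core. Hence the two processes have the same law
until they leave $O$ \cite[Section 4.4]{FOT}.

Start the reflected process from a symmetric law $f_0=h_0\pi_N|_O$ with $h_0$ bounded.
Its law at time $t$ is $f_t=h_t\pi_N|_O$, where $h_t$ is symmetric and
$h_t\le\sup h_0$. Put
\[
v_i:=\nabla_i\log h_t,\qquad F_N(f_t):=\frac1N\int\log h_t\,df_t .
\]
For smooth symmetric $\Phi$, the following quantities are absolutely continuous in
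$t$, with
\begin{equation}\label{forward}
\frac d{dt}\int\Phi\,df_t=-N\int\nabla_1\Phi\cdot v_1\,df_t,\qquad
\frac d{dt}F_N(f_t)=-\int|v_1|^2df_t .
\end{equation}
The first identity is the definition of the semigroup. For the second, differentiate
$\int_O(h_t+\eps)\log(h_t+\eps)\,d\pi_N$ and let $\eps\to0$ in the integrated identity.
In particular $\sqrt{h_t}\in W^{1,2}(O)$ for almost every $t$.

Let $\PP_\pi$ be the stationary path measure, of total mass $\pi_N(O)$. For $\eps>0$
there is $C_\eps$ such that
\begin{equation}\label{lz}
\PP_\pi\Big(\sup_{s\le\tau}d(\delta_N(s),\delta_N(0))>\eps\Big)
\le C_\eps\,\pi_N(O)\,e^{-N/(C_\eps\tau)} .
\end{equation}
Indeed, up to an error $\eps/2$, the distance $d$ is computed by finitely many smooth
$1$-Lipschitz functions $u$. By the Lyons-Zheng decomposition
\cite[Theorem 5.7.1]{FOT}, the increments of $\la\delta_N,u\ra$ are half differences of
increments of a forward and a backward continuous martingale. Their brackets are at
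most $2\tau/N$, so \eqref{lz} follows from the exponential martingale inequality.

\subsection{Static estimates}

By a \emph{partition} we mean a finite partition of $X$ into Borel cells with positive
volume and null boundary. Given a partition and $m>0$, define
\[
Ru(x):=-\frac1m\log\Big(\frac1{dV(A)}\int_Ae^{-mu}dV\Big)\in[-\infty,\infty[,
\]
where $A$ is the cell containing $x$. The operator $R$ is monotone and commutes with
adding constants. Suppose that $u_j$ is a bounded function on $X$ depending measurably
on $x_1,\dots,x_j$, and that the $R_j$ are such operators with a common $m$.
Integrating out the variables in decreasing order gives, for $N'\le N$,
\begin{equation}\label{mart}
\int_{X^N}\exp\Big(m\sum_{j=0}^{N'-1}(R_ju_j-u_j)(x_{j+1})\Big)dV^{\otimes N}=1 .
\end{equation}

We first identify the potentials $\phi^{(i)}$.

\begin{prop}\label{prop:lagrange}
Let $H(\mu)<\infty$ and $\eta,A>0$. There is a neighbourhood $\cV$ of $\mu$ such that,
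for large $N$,
\[
dV^{\otimes N}\big\{\delta_N\in\cV,\ \max_i\|\phi^{(i)}-\phi_\mu\|_1>\eta\big\}
\le e^{-AN}.
\]
\end{prop}

\begin{proof}
Fix $\phi\ne\phi_\mu$ in $\PSH_0$. By symmetry and compactness, it is enough to find
neighbourhoods $\mathcal W$ of $\phi$ and $\cV$ of $\mu$ such that the event
$\{\phi^{(N)}\in\mathcal W,\ \delta_N\in\cV\}$ has measure at most $e^{-(A+1)N}$.

Choose a constant $c$ such that $\phi-\phi_\mu-c$ takes both signs on sets of positive
volume. Then $\max(\phi,\phi_\mu+c)$ does not differ from $\phi_\mu$ by a constant, so
it does not maximize $\cE-\la\mu,\cdot\ra$. This means that
\[
\cE(\max(\phi,\phi_\mu+c))-\cE(\phi_\mu+c)<\la\mu,(\phi-\phi_\mu-c)_+\ra .
\]
Approximating $\phi$ and $\phi_\mu+c$ from above, we find continuous $a,b\in\PSH$ with
$a\ge\max(\phi,b)$, and $\kappa>0$, such that
\begin{equation}\label{gap}
\la\mu,(\phi-\kappa-b)_+\ra>\cE(a)-\cE(b)+3\kappa .
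\end{equation}
For $0\le j\le N-1$ set
\[
Q_j:=G_a+\sum_{i\le j}e^{-kb(x_i)}q_{x_i},\qquad
u_j:=\Big(\frac1k\log B_{Q_j}-b\Big)_+ .
\]
Since $a\ge b$, we have $Q_{N-1}\le e^{o(k)}G_b$. By \eqref{rankone} and \eqref{bb},
every configuration therefore satisfies
\begin{equation}\label{budget}
\sum_{j=0}^{N-2}u_j(x_{j+1})\le\frac1k\log\frac{\det Q_{N-1}}{\det G_a}
\le N(\cE(a)-\cE(b)+o(1)).
\end{equation}

If $\mathcal W$ is small and $\phi^{(N)}\in\mathcal W$, then $\phi^{(N)}\le a+\kappa$.
Hence $Q_j(\ell_N)=G_a(\ell_N)\le e^{k\kappa}$, which gives
$u_j\ge(\phi^{(N)}-\kappa-b)_+$ for all $j$. Take $m:=(A+1)/\kappa$. The function
$(\phi-\kappa-b)_+$ is bounded and $\mu$ is absolutely continuous. So \eqref{gap}
remains true with $R(\phi-\kappa-b)_+$ on the left, if the partition is fine enough.
The finitely many values of $R(\phi'-\kappa-b)_+$ depend continuously on
$\phi'\in\PSH_0$, and the masses of the cells are continuous at $\mu$. Thus, for small
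$\mathcal W$ and $\cV$ and large $N$,
\[
\sum_{j=0}^{N-2}Ru_j(x_{j+1})\ge N(\cE(a)-\cE(b)+2\kappa)
\]
on the event in question. By \eqref{budget}, the sum in \eqref{mart} is then at least
$\kappa N$. Markov's inequality concludes the proof.
\end{proof}

The lower bound on $U$ needs two preparatory lemmas.

\begin{lem}\label{lem:cells}
Given $m,\eps>0$, every sufficiently fine partition satisfies
$dV\{|R\psi-\psi|>\eps\}\le\eps$ for all $\psi\in\PSH$.
\end{lem}

\begin{proof}
By compactness it suffices to show that $R_l\psi_l\to\psi$ in measure, when
$\psi_l\to\psi$ in $\PSH_0$ and the mesh of the $l$th partition tends to zero. The
function $e^{-2m\psi}$ is locally integrable outside a proper analytic subset. Let $K$
be a compact set disjoint from it. By the Demailly-Koll\'ar theorem,
$e^{-m\psi_l}\to e^{-m\psi}$ in $L^1$ near $K$. So the cell averages of $e^{-m\psi_l}$
converge to $e^{-m\psi}$ in $L^1(K)$.
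\end{proof}

\begin{lem}\label{lem:few}
Let $a$ be a smooth K\"ahler potential and $m\ge1$. There is $\eps>0$ such that the
following holds for large $k$. If $W\subset H^0(X,kL)$ has codimension at most
$\eps N$, then
\[
\psi_W:=\frac1k\log\sup_{s\in W}\frac{\|s\|^2}{G_a(s)}
\quad\text{satisfies}\quad\int e^{-m(\psi_W-a)}dV\le2 .
\]
\end{lem}

\begin{proof}
Consider a sequence with $k\to\infty$ and $\operatorname{codim}W=o(N)$. By the
Bergman kernel asymptotics \cite{Ti1}, $cN\le e^{-ka}B_{G_a}\le CN$. The function
$e^{-ka}(B_{G_a}-e^{k\psi_W})$ is non-negative, with integral
$\operatorname{codim}W$. Hence $\psi_W\to a$ in measure, and so in $\PSH$. The
Demailly-Koll\'ar theorem shows that the integral tends to $1$.
\end{proof}

\begin{lem}\label{lem:lower}
Let $\mu$ be absolutely continuous, $a$ a smooth K\"ahler potential, $m\ge1$ and
$\eta>0$. Put $\sigma_i:=\phi^{(i)}-\sup(\phi^{(i)}-a)$. There are a constant $M$, a
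neighbourhood $\cV$ of $\mu$, and functions $D_N\ge0$ with
$\int e^{mD_N}dV^{\otimes N}\le3^N$, such that for large $N$
\[
U+2\log(2+|U|)\ge
N\Big(\min_i\la\mu,\max(\sigma_i,-M)\ra-\cE(a)-\eta\Big)-D_N
\]
almost everywhere on $\{\delta_N\in\cV\}$.
\end{lem}

\begin{proof}
\emph{Choice of the parameters.} Take $\eps<1/2$ as in Lemma \ref{lem:few}, so small
that $\eps(2\|a\|_\infty+1)\le\eta/4$. Let $\cK$ be the compact set of $\psi\in\PSH$
with $|\sup(\psi-a)|\le1$. Choose $M\ge\|a\|_\infty$ such that
$\mu\{\psi<1-M\}\le\eps/4$ for all $\psi\in\cK$. By Lemma \ref{lem:cells} we can choose
a partition, and then $\cV$, such that for all $\nu\in\cV$ and $\psi\in\cK$
\begin{equation}\label{choice}
\nu\{R\psi<-M\}\le\eps,\qquad
\la\nu,\max(R\psi,-M)\ra\ge\la\mu,\max(\psi,-M)\ra-\eta/4 .
\end{equation}

\emph{Definition of $D_N$.} Let $S\subset\{1,\dots,N\}$ and $l\in\mathbb Z$. List the
points as $y_1,\dots,y_N$, first those with index in $S$ and then the others, each
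group in increasing order of index. Set
\[
Q_j:=2^lG_a+\sum_{i\le j}q_{y_i},\qquad\psi_j:=\frac1k\log(2^lB_{Q_j}).
\]
For $j<|S|$ let $R_j$ be the operator of the partition with a single cell. For
$j\ge|S|$ let $R_j:=R$. Define
\[
D_{S,l}:=\sum_{j=0}^{N-1}(R_j\psi_j-\psi_j)(y_{j+1}),\qquad
e^{mD_N}:=1+\sum_{S,l}\frac{e^{mD_{S,l}}}{(1+|l|)^2}.
\]
By \eqref{mart}, $\int e^{mD_N}dV^{\otimes N}\le1+3\cdot2^N$, which is at most $3^N$
for large $N$.

\emph{The estimate.} Fix a configuration with $\delta_N\in\cV$ and $U>-\infty$. Let
$\lambda$ be the least eigenvalue of $G:=\sum q_{x_i}$ relative to $G_a$, and let $s$
be an eigenvector with $G_a(s)=1$. By \eqref{bb}, $\sigma:=\frac1k\log\|s\|^2$ lies in
$\cK$ for large $k$. We choose $l$ and $S$ by
\[
2^l\le\lambda<2^{l+1},\qquad S:=\{i:R\sigma(x_i)<-M\}.
\]
Then $|S|\le\eps N$ by \eqref{choice}. All the eigenvalues are at most $e^{Ck}$, and
their product is $e^{kU}/\det G_a$. Hence $1+|l|\le CkN(2+|U|)$, and
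\[
D_{S,l}\le D_N+2\log(2+|U|)+o(N).
\]
Since $Q_N\le2G$, formulas \eqref{rankone} and \eqref{bb} give
\[
U\ge\frac1k\log\det G_a+\sum_j\psi_j(y_{j+1})-\frac{N\log2}k
=-N\cE(a)+\sum_jR_j\psi_j(y_{j+1})-D_{S,l}+o(N).
\]

It remains to bound the last sum from below. If $j<|S|$, then $\psi_j\ge\psi_W$, where
$W$ is the space of sections vanishing at $y_1,\dots,y_j$. So
$R_j\psi_j\ge-\|a\|_\infty-1$ by Lemma \ref{lem:few}.

Now let $|S|\le j\le N-1$. Since $Q_j(s)\le3\cdot2^l$, we have
$\psi_j\ge\sigma-k^{-1}\log3$. Let $i$ be the index with $x_i=y_N$, and let $\ell$ be
the multiple of $\ell_i$ with potential $\sigma_i$. It vanishes at $y_1,\dots,y_{N-1}$,
so $Q_j(\ell)=2^lG_a(\ell)\le2^l$ and $\psi_j\ge\sigma_i$. The index of $y_{j+1}$ is
not in $S$, and therefore
\[
R\psi_j(y_{j+1})\ge\max(R\sigma_i(y_{j+1}),-M)-k^{-1}\log3 .
\]
As $\max(R\sigma_i,-M)\le\|a\|_\infty$, summation gives
\[
\sum_jR_j\psi_j(y_{j+1})\ge
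N\la\delta_N,\max(R\sigma_i,-M)\ra-\eps N(2\|a\|_\infty+1)-o(N).
\]
The lemma now follows from \eqref{choice}.
\end{proof}

\begin{prop}\label{prop:energy}
Let $H(\mu)<\infty$.
\begin{enumerate}
\item For every $p\ge1$ there are an open neighbourhood $\cV$ of $\mu$ and a constant
$C$ such that $\int_{\{\delta_N\in\cV\}}e^{-pU}dV^{\otimes N}\le e^{CN}$ for large $N$.
Moreover $pE\le H+C$ on $\cV$.
\item For every $\eta,A>0$ there is a neighbourhood $\cV$ of $\mu$ such that
$dV^{\otimes N}\{\delta_N\in\cV,\ U<-N(E(\mu)+\eta)\}\le e^{-AN}$ for large $N$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Lemma \ref{lem:lower} with $a=0$ and $m=2p$ gives $-U\le CN+2D_N$, which proves
the first claim. Let $\nu\in\cV$ have finite entropy, and let $f$ be $\nu^{\otimes N}$
conditioned on $\{\delta_N\in\cV\}$. By the law of large numbers,
$H(f|dV^{\otimes N})=NH(\nu)+o(N)$. The entropy inequality gives
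$-p\int U\,df\le N(H(\nu)+C)+o(N)$. By \eqref{upper} we get
$p(\cE(a)-\la\nu,a\ra)\le H(\nu)+C$ for all continuous $a\in\PSH$, and so
$pE(\nu)\le H(\nu)+C$.

(2) Choose a smooth K\"ahler potential $a\ge\phi_\mu$ with
$\cE(a)\le\cE(\phi_\mu)+\eta$. Apply Lemma \ref{lem:lower} with $m\ge(A+3)/\eta$. Then
$D_N\le\eta N$ outside a set of measure $e^{-(A+1)N}$. If $\phi^{(i)}$ is close enough
to $\phi_\mu$, then $\sigma_i\ge\phi^{(i)}-\eta$ and
$\la\mu,\max(\sigma_i,-M)\ra\ge\la\mu,\phi_\mu\ra-2\eta$. After shrinking $\cV$,
Proposition \ref{prop:lagrange} shows that this holds for all $i$ outside another set
of measure $e^{-(A+1)N}$. On the remaining set,
$U+2\log(2+|U|)\ge-N(E(\mu)+5\eta)$. This proves (2) with $6\eta$ in place of $\eta$.
\end{proof}

The dynamic argument uses these estimates in the following form.

\begin{prop}\label{prop:laplace}
Every compact set of measures of finite entropy has an open neighbourhood $\cU$ with
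the following properties, where $O:=\{\delta_N\in\cU\}\subset X^N$. We have
$2\gamma E\le H+C$ on $\overline\cU$, and $\pi_N(O)\le e^{CN}$ for large $N$. For every
continuous function $\Phi$ on $\cP(X)\times\PSH_0$,
\begin{equation}\label{laplace}
\limsup_{N\to\infty}\frac1N\log\int_Oe^{N\Phi(\delta_N,\phi^{(1)})}d\pi_N
\le\sup_{\mu\in\overline\cU,\ H(\mu)<\infty}\big(\Phi(\mu,\phi_\mu)-F(\mu)\big).
\end{equation}
\end{prop}

\begin{proof}
Cover the compact set by finitely many neighbourhoods given by Proposition
\ref{prop:energy}(1), with $p\ge2\gamma$. Choose $\cU$ with closure in their union. The
first claim is then clear. By the Cauchy-Schwarz inequality,
\begin{equation}\label{cs}
\pi_N(B)\le e^{CN}dV^{\otimes N}(B)^{1/2}\quad\text{for all }B\subset O .
\end{equation}
Fix $\eta,A>0$ and $\mu\in\overline\cU$. If $H(\mu)=\infty$, Sanov's theorem gives a
neighbourhood $\cV$ of $\mu$ with $dV^{\otimes N}\{\delta_N\in\cV\}\le e^{-AN}$. If
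$H(\mu)<\infty$, it gives one with
$dV^{\otimes N}\{\delta_N\in\cV\}\le e^{-N(H(\mu)-\eta)}$. In the second case, by
Propositions \ref{prop:lagrange} and \ref{prop:energy}(2), we can also arrange that
\[
\Phi(\delta_N,\phi^{(1)})-\gamma U/N\le\Phi(\mu,\phi_\mu)+\gamma E(\mu)+\eta
\]
on $\{\delta_N\in\cV\}$, outside a set of measure $2e^{-AN}$. Cover $\overline\cU$ by
finitely many such $\cV$, and bound the contribution of the exceptional sets by
\eqref{cs}. Letting $A\to\infty$ and $\eta\to0$ proves \eqref{laplace}.
\end{proof}

\subsection{The modulated free energy}

Fix $T<T_*$, and let $\cU$ be given by Proposition \ref{prop:laplace} for a compact set
containing $\{\mu_t:t\le T\}$. All the constants below are uniform in $t\in[0,T]$. Put
$r:=2+1/n$, so that $W^{1,2}(X)$ embeds compactly in $L^r$. Given $\phi\in\PSH_0$, we
always write
\[
\psi:=\phi-\phi_t-\la\mu_t,\phi-\phi_t\ra .
\]
These functions are uniformly bounded above. By the Demailly-Koll\'ar theorem,
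$e^{p|\psi|}\to1$ in $L^1$ as $\|\psi\|_1\to0$, for every $p$. Define
\begin{align*}
F_t(\mu)&:=F(\mu)-F(\mu_t)-\la\mu-\mu_t,\xi_t\ra,\\
\Xi_t(\mu,\phi)&:=d(\mu,\mu_t)^2+\|\psi\|_r^2
+\Big|\int\psi\dot\rho_t\,dV-\la\mu-\mu_t,\dot\phi_t\ra\Big| .
\end{align*}
The function $\Xi$ is continuous on $[0,T]\times\cP(X)\times\PSH_0$. The modulated free
energy $F_t$ need not be non-negative, but finitely many modes are enough to correct
this.

\begin{lem}\label{lem:coercive}
There are smooth functions $e_1,\dots,e_J$ and a constant $C_0$ such that, with
$\Pi_t(\mu):=\sum_j\la\mu-\mu_t,e_j\ra^2$,
\[
\Xi_t(\mu,\phi_\mu)\le C_0\big(F_t(\mu)+\Pi_t(\mu)\big)
\]
for all $\mu\in\overline\cU$ of finite entropy.
\end{lem}

\begin{proof}
Take $\phi=\phi_\mu$, and put $H_t:=H(\mu|\mu_t)$ and $I:=\la\mu_t-\mu,\psi\ra$. Then
$F_t=H_t-\gamma E_t$, where
\[
E_t:=E(\mu)-E(\mu_t)+\la\mu-\mu_t,\phi_t\ra
=\cE(\phi_t+\psi)-\cE(\phi_t)-\la\mu,\psi\ra\le I
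\]
by concavity of $\cE$. We will prove that $\Xi_t\le CH_t$ and that
$\gamma E_t\le\frac34H_t+\Pi_t$.

\emph{Step 1: $\Xi_t\le CI+CH_t$.} Write $\omega_t:=\omega+dd^c\phi_t$ and
$\omega':=\omega_t+dd^c\psi$, and suppose first that $\psi$ is smooth. Up to the factor
$\int\omega^n$,
\[
I=\sum_{j=0}^{n-1}\int d\psi\wedge d^c\psi\wedge\omega'^j\wedge\omega_t^{n-1-j}.
\]
Hence $\|\psi\|_r^2\le C\|\nabla\psi\|_2^2\le CI$. Up to the same factor,
$\dot\rho_t\,dV=n\,dd^c\dot\phi_t\wedge\omega_t^{n-1}$. So the last term in $\Xi_t$ is
the absolute value of
\[
\int\dot\phi_t\big(\omega'^n-\omega_t^n-n\,dd^c\psi\wedge\omega_t^{n-1}\big)
=-\sum_{j=0}^{n-2}(n-1-j)\int d\psi\wedge d^c\psi\wedge dd^c\dot\phi_t\wedge
\omega'^j\wedge\omega_t^{n-2-j}.
\]
This is at most $CI$, because $\pm dd^c\dot\phi_t\le C\omega_t$. The resulting
inequalities extend to all $\phi_\mu$ by decreasing approximation. Finally,
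$d(\mu,\mu_t)^2\le CH_t$ by Pinsker's inequality.

\emph{Step 2: $I\le CH_t$.} Let $\la\mu_t,\chi\ra=0$ and $p>0$. The entropy inequality,
the bound $e^x\le1+x+x^2e^{|x|}$ and H\"older's inequality give
\begin{equation}\label{quad}
\la\mu_t-\mu,\chi\ra\le\frac{H_t}p+Cp\,\|\chi\|_r^2\,\|e^{p|\chi|}\|_{r/(r-2)} .
\end{equation}
For $\chi=\psi$ and small $p$, the last factor is uniformly bounded. Thus
$I\le H_t/p+CpI$, and the claim follows by taking $p$ small.

\emph{Step 3: the bound on $E_t$.} Let $(e_j')$ be an orthonormal basis of
eigenfunctions of $\Delta$, and set $\Pi^J:=\sum_{j\le J}\la\mu-\mu_t,e_j'\ra^2$. Let
$\psi_J$ be the projection of $\psi$ on the first $J$ eigenfunctions, and put
$\chi:=\psi-\psi_J+\la\mu_t,\psi_J\ra$. By compactness of the Sobolev embedding,
$\|\chi\|_r^2\le\eta_JI$ with $\eta_J\to0$. Also
$\la\mu_t-\mu,\psi_J\ra\le I/4+C\Pi^J$. Apply \eqref{quad} with $p=4\gamma$, and fix
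$J$ with $2Cp\eta_J\le1/4$. By Step 2 there is $\beta_0>0$ such that the last factor in
\eqref{quad} is at most $2$ when $H_t\le\beta_0$. In that case
$I\le H_t/p+I/2+C\Pi^J$, and so $\gamma E_t\le H_t/2+C\Pi^J$.

On $\overline\cU$ we have $\gamma E_t\le H_t/2+C$. Hence $\gamma E_t\le\frac34H_t$ as
soon as $H_t\ge\beta_1$, for a suitable $\beta_1$.

Finally, the pairs $(t,\mu)$ with $H_t\le\beta_1$ and $\gamma E_t\ge\frac34\beta_0$
form a compact set, on which $E_t$ is bounded and $\mu\ne\mu_t$. After increasing $J$,
the function $\Pi^J$ has a positive lower bound on this set. All three cases are
therefore covered by taking for $e_j$ a large multiple of $e_j'$.
\end{proof}

The next lemma controls the interaction felt by one particle when the others are
frozen. It involves no derivative of $\psi$.

\begin{lem}\label{lem:slice}
Let $\phi\in\PSH_0$, and let $z\ge0$ in $W^{1,2}(X)$ be such that
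$\nu:=z^2e^{-\gamma\psi}\mu_t$ is a probability measure. Put $y:=\nabla\log z^2$ and
$\cJ:=\int|y|^2d\nu$. If $\cJ<\infty$, then
\[
\Big|\int\Big(\nabla\xi_t\cdot y+\frac{\dot\rho_t}{\rho_t}\Big)d\nu
+\gamma\int\psi\dot\rho_t\,dV\Big|\le\frac14\cJ+C\|\psi\|_r^2 .
\]
\end{lem}

\begin{proof}
The left hand side is at most $C\sqrt{\cJ}+C$. So we may assume that $\|\psi\|_r$ is as
small as we like. Put $w:=e^{-\gamma\psi}-1$ and $p:=2r/(r-2)$. Then $\|w\|_p$ is
small, and H\"older's inequality gives
\[
\|w\|_2\le C\|\psi\|_r,\qquad\|w+\gamma\psi\|_1\le C\|\psi\|_r^2 .
\]
Since $\psi$ is bounded above, $\|\nabla z\|_2^2\le C\cJ$. Hence
$\|z-\bar z\|_r\le C\sqrt\cJ$, where $\bar z$ is the mean of $z$. In $L^2((1+w)\mu_t)$
the function $z$ has norm $1$, the function $z-\bar z$ has norm $O(\sqrt\cJ)$, and the
constant $1$ has norm $1+O(\|w\|_1)$. It follows that
\[
\|z-1\|_r\le C(\sqrt\cJ+\|\psi\|_r).
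\]
The equation $\dot\rho_t=\dv(\rho_t\nabla\xi_t)$ gives
$\int(\rho_t\nabla\xi_t\cdot\nabla z^2+\dot\rho_tz^2)\,dV=0$. So the expression to be
estimated equals
\[
\int\Big(2wz\,\rho_t\nabla\xi_t\cdot\nabla z+\dot\rho_t\,w(z^2-1)
+\dot\rho_t\,(w+\gamma\psi)\Big)dV .
\]
Its absolute value is at most a constant times
\[
\big(\|\nabla z\|_2+\|z-1\|_r\big)\big(\|w\|_2+\|w\|_p\|z-1\|_r\big)+\|\psi\|_r^2 .
\]
As $\|w\|_p$ is small, Young's inequality finishes the proof.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:chaos}}\label{sec:conclusion}

Run the reflected process in $O=\{\delta_N\in\cU\}$. As initial law $f_0$ take
$\mu_0^{\otimes N}$ conditioned on $O$, an event whose probability tends to $1$. By
\eqref{upper} we have $h_0\le e^{CN}$. Write $\EE$ for the expectation under $f_t$, and
set
\[
Y_N(t):=F_N(f_t)-F(\mu_t)-\EE\la\delta_N-\mu_t,\xi_t\ra+\EE\,\Pi_t(\delta_N).
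\]
By \eqref{upper} with $a=\phi_0$ and the law of large numbers,
$F_N(f_0)\le F(\mu_0)+o(1)$. Hence $Y_N(0)\le o(1)$.

\emph{Step 1: $Y_N$ controls $\Xi$.} Apply \eqref{laplace} to
\[
\Phi_t(\mu,\phi):=C_0^{-1}\Xi_t(\mu,\phi)-\Pi_t(\mu)+F(\mu_t)+\la\mu-\mu_t,\xi_t\ra .
\]
By Lemma \ref{lem:coercive} the right hand side of \eqref{laplace} is at most $0$. The
entropy inequality then gives $\EE\,\Phi_t(\delta_N,\phi^{(1)})\le F_N(f_t)+o(1)$. The
error is uniform in $t$, because $t\mapsto\Phi_t$ is continuous in the sup norm. In
other words,
\begin{equation}\label{control}
\EE\,\Xi_t(\delta_N,\phi^{(1)})\le C_0Y_N(t)+o(1).
\end{equation}

\emph{Step 2: the derivative of $Y_N$.} Put $y:=v_1-\nabla\xi_t(x_1)$, and let $\psi$
correspond to $\phi=\phi^{(1)}$. By \eqref{diss}, \eqref{forward} and symmetry, for
almost every $t$,
\[
Y_N'=-\EE|y|^2-\EE[\nabla\xi_t(x_1)\cdot y]-\EE\la\delta_N-\mu_t,\dot\xi_t\ra
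+\frac d{dt}\EE\,\Pi_t(\delta_N).
\]
With $c_j:=\la\delta_N-\mu_t,e_j\ra$, the last term equals
\[
-2\sum_j\EE\Big[c_j\Big(\nabla e_j(x_1)\cdot y
+\la\delta_N-\mu_t,\nabla e_j\cdot\nabla\xi_t\ra\Big)\Big]
\le\frac14\EE|y|^2+C\,\EE\,d(\delta_N,\mu_t)^2 .
\]
Since $\dot\xi_t=\dot\rho_t/\rho_t+\gamma\dot\phi_t$ and $\int\dot\rho_t\,dV=0$, the two
middle terms add up to
\[
-\EE Z+\gamma\,\EE\Big[\int\psi\dot\rho_t\,dV-\la\delta_N-\mu_t,\dot\phi_t\ra\Big],
\]
where
\[
Z:=\nabla\xi_t(x_1)\cdot y+\frac{\dot\rho_t}{\rho_t}(x_1)
+\gamma\int\psi\dot\rho_t\,dV .
\]

To estimate $\EE Z$, condition on $x'=(x_2,\dots,x_N)$. Suppose first that
$X\times\{x'\}\subset O$. The conditional law of $x_1$ is then
$z^2e^{-\gamma\psi}\mu_t$, where $z^2$ is a constant multiple of
$h_t(\cdot,x')e^{-\xi_t}$. For almost every such $x'$ we have $z\in W^{1,2}(X)$ and
$y=\nabla\log z^2$, so Lemma \ref{lem:slice} applies. If $X\times\{x'\}\not\subset O$,
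then $\delta_N$ is within $O(1/N)$ of the complement of $\cU$. For large $N$ this forces
$d(\delta_N,\mu_t)\ge c$, and hence $|Z|\le\frac14|y|^2+Cd(\delta_N,\mu_t)^2$.
Altogether,
\[
Y_N'(t)\le C\,\EE\,\Xi_t(\delta_N,\phi^{(1)}).
\]
Combining this with \eqref{control} and Gronwall's lemma, we find that $Y_N$ and
$\EE\,\Xi_t$ tend to $0$ uniformly on $[0,T]$. In particular
\begin{equation}\label{marginal}
\EE\,d(\delta_N,\mu_t)^2\to0,\qquad F_N(f_t)\to F(\mu_t).
\end{equation}

\emph{Step 3: convergence of the paths.} We have $h_t\le e^{CN}$ and
$\pi_N(O)\le e^{CN}$. By \eqref{lz}, for each $\eps>0$ there is therefore $\tau>0$ such
that, on any given time interval of length $\tau$, the empirical measure moves by more
than $\eps$ with probability $o(1)$. Applying \eqref{marginal} on a finite grid of
times, we get $\sup_{t\le T}d(\delta_N(t),\mu_t)\to0$ in probability for the reflected
process. So, with probability tending to $1$, it stays in a compact subset of $O$
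during $[0,T]$. Such paths have the same law for the original process. This proves
Theorem \ref{thm:chaos}. \qed

\section{The limiting equation and K\"ahler-Einstein metrics}\label{sec:three}

\subsection{The blow-up criterion: proof of Theorem \ref{thm:pde}(1)}
\label{sec:criterion}

Equation \eqref{pde} has the integral form
\begin{equation}\label{duhamel}
\rho_t=e^{(t-t_0)\Delta}\rho_{t_0}
+\gamma\int_{t_0}^te^{(t-s)\Delta}\dv(\rho_s\nabla\phi_s)\,ds .
\end{equation}
By Yau's theorem \cite{Ya} and the implicit function theorem,
$\rho\mapsto\rho\nabla\phi$ is a Lipschitz map into $C^\alpha$ on a
$C^\alpha$-neighbourhood of any smooth positive probability density. The operator
$e^{s\Delta}\dv$ has norm $O(s^{-1/2})$ on $C^\alpha$. Hence \eqref{duhamel} has a
unique solution for short time, and it is smooth by Schauder theory. If $T_*<\infty$,
then $\log\rho_t$ is unbounded in some $C^l$, since otherwise the solution could be
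continued.

It is therefore enough to prove the uniform bounds on $[0,T_*)$. In \eqref{duhamel} we
will take $t_0=0$ for small times, where the first term is controlled by the initial
data. Otherwise we take $t-t_0$ comparable to a fixed $\tau$, and the first term is
controlled by the mass.

\emph{Step 1: small Lelong numbers give a small drift.} In a coordinate chart let $u$
be the sum of $\phi\in\PSH_0$ and a local potential of $\omega$. The quantity
\[
\sup_{B(x,2\varrho)}u-\sup_{B(x,\varrho)}u
\]
is continuous in $(\phi,x)$. As $\varrho\downarrow0$ it decreases to a fixed multiple
of the Lelong number at $x$. By compactness it is at most $C\eps_0$ for all
$\varrho\le\varrho_0$, uniformly for $\phi$ in the closure of $\{\phi_t\}$. The psh
functions $v\le0$ on $B(0,2)$ with $\sup_{B(0,1)}v\ge-1$ form a compact family, which is
bounded in $W^{1,3/2}(B(0,1))$ \cite[Theorem 4.1.8]{Ho}. Rescaling, and decreasing
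$\varrho_0$, we get
\[
\varrho\,\Big(\varrho^{-2n}\int_{B(x,\varrho)}|\nabla\phi_t|^{3/2}dV\Big)^{2/3}
\le C\eps_0\qquad(\varrho\le\varrho_0).
\]

The Fefferman-Phong inequality, in the form proved in \cite{CF}, states the following.
For $1<p<q\le D$ and $u\in C_c^\infty(\mathbb R^D)$,
\[
\|bu\|_p\le C\sup_{x,\varrho}\varrho
\Big(\varrho^{-D}\int_{B(x,\varrho)}|b|^q\Big)^{1/q}\,\|\nabla u\|_p .
\]
We use it with $p=4/3$, $q=3/2$, $D=2n$, and a partition of unity of bounded overlap at
scale $\varrho_0$. This gives
\begin{equation}\label{fp}
\|\nabla\phi_t\cdot\nabla f\|_{4/3}\le
C_1\eps_0\|\nabla^2f\|_{4/3}+C\|\nabla f\|_{4/3},
\end{equation}
where $C_1$ does not depend on the solution. For related uses of drifts with small
Morrey norm in linear equations, see \cite{Ki}.

\emph{Step 2: an $L^p$ bound with $p>1$.} Let $w$ be the last term in \eqref{duhamel},
on an interval $[t_0,t_1]$ of length at most $2\tau\le1$. Given a smooth function $G$,
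solve $-\partial_tf-\Delta f=G$ with $f(t_1)=0$. Then
\[
\iint wG=-\gamma\iint\rho\,\nabla\phi\cdot\nabla f .
\]
In space-time norms, parabolic $L^p$ theory gives
$\|\nabla^2f\|_{4/3}\le C_2\|G\|_{4/3}$ and $\|\nabla f\|_{4/3}\le C\sqrt\tau\|G\|_{4/3}$,
where $C_2$ depends only on $g$ and $dV$. We now fix $\eps_0$ with
$\gamma C_1C_2\eps_0\le1/8$, and then $\tau$ small. By \eqref{fp} and duality,
$\|w\|_4\le\frac14\|\rho\|_4$ on $[t_0,t_1]\times X$.

For $T<T_*$, let $K$ be the supremum of the space-time $L^4$ norms of $\rho$ over the
subintervals of $[0,T]$ of length at most $\tau$. For an interval starting at $t$, take
$t_0=\max(0,t-\tau)$. We obtain $K\le C+K/2$, so $K$ is bounded independently of $T$.
Moreover,
\[
\|\rho_s\nabla\phi_s\|_{12/11}\le\|\rho_s\|_4\|\nabla\phi_s\|_{3/2}\le C\|\rho_s\|_4 .
\]
Hence \eqref{duhamel} and H\"older's inequality in time give
\[
\|\rho_t\|_{12/11}\le C+C\int_{t_0}^t(t-s)^{-1/2}\|\rho_s\|_4\,ds\le C .
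\]

\emph{Step 3: H\"older bounds.} By Ko{\l}odziej's theorem \cite{Ko}, an $L^p$ bound
with $p>1$ on the density gives a uniform bound on $\phi_t$ in $C^\alpha$, for some
$\alpha\in(0,1)$. The rest of this step applies to any $\alpha\in(0,1)$ for which such
a bound holds.

The Caccioppoli inequality for subharmonic functions shows that the mean of
$|\nabla\phi_t|^2$ on a ball of radius $\varrho$ is $O(\varrho^{2\alpha-2})$. Let $p_s$
be the heat kernel. The Gaussian bounds on $p_s$ and its derivatives give, for
$s\le1$ and $j=0,1$,
\begin{equation}\label{kato}
\int|\nabla_x^j\nabla_yp_s(x,y)|\,|\nabla\phi_t(y)|\,dV(y)\le Cs^{(\alpha-2-j)/2},
\qquad e^{s\Delta}|\nabla\phi_t|^2\le Cs^{\alpha-1}.
\end{equation}
Let $M$ be the supremum of $\rho$ on $[0,T]\times X$. Then \eqref{duhamel} gives
$M\le C_\tau+C\tau^{\alpha/2}M$, and taking $\tau$ small bounds $M$ independently of
$T$. Since
\[
\int_0^1\min\big(s^{(\alpha-2)/2},\varrho s^{(\alpha-3)/2}\big)ds\le C\varrho^\alpha,
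\]
the same formula bounds $\rho_t$ in $C^\alpha$.

For a lower bound put $v:=\log(M/\rho)\ge0$. As $g$ is K\"ahler and $\phi_t$ is
$\omega$-psh, we have $\Delta\phi_t\ge-C-C|\nabla\phi_t|$. Therefore
\[
\partial_tv-\Delta v=-|\nabla v|^2+\gamma\nabla\phi\cdot\nabla v-\gamma\Delta\phi
\le C(1+|\nabla\phi|^2).
\]
By \eqref{kato}, $v$ is bounded for $t\le1$, and $v_t\le e^\Delta v_{t-1}+C$ for
$t\ge1$. The set $\{\rho_{t-1}\ge1/2\}$ has volume at least $1/(2M)$, and
$v_{t-1}\le\log2M$ on it. As $p_1$ is positive, we get
$\sup v_t\le(1-c)\sup v_{t-1}+C$. So $v$ is uniformly bounded, and $\log\rho_t$ is
bounded in $C^\alpha$.

\emph{Step 4: higher regularity.} We improve the exponent by interpolation. (One could
also use the recent preprint \cite{LWZ}.) Fix $t$ and write
$\MA(\phi)=e^{\phi+G}dV$, where $G$ is bounded in $C^\alpha$. Choose smooth $G_\eps$
with $|G_\eps-G|\le C\eps^\alpha$ and $|\nabla^2G_\eps|\le C\eps^{\alpha-2}$. Solve
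$\MA(\phi_\eps)=e^{\phi_\eps+G_\eps}dV$, and put $\omega':=\omega+dd^c\phi_\eps$. By the
maximum principle, $|\phi_\eps-\phi|\le C\eps^\alpha$. The Aubin-Yau inequality
\cite{Ya} gives
\[
\Delta_{\omega'}\log\tr_\omega\omega'\ge
-\frac{C\eps^{\alpha-2}}{\tr_\omega\omega'}-B\tr_{\omega'}\omega ,
\]
where $B$ depends only on $\omega$. At a maximum point of
$\log\tr_\omega\omega'-(B+1)\phi_\eps$ we therefore have
$\tr_{\omega'}\omega\le C+C\eps^{\alpha-2}/\tr_\omega\omega'$. Also
$\tr_\omega\omega'\le C(\tr_{\omega'}\omega)^{n-1}$. It follows that
\[
|\Delta_\omega\phi_\eps|\le C\eps^{-\kappa}\ \text{ on }X,\qquad
\kappa:=(2-\alpha)(n-1)/n .
\]
Thus $\|s\Delta_\omega e^{s\Delta_\omega}\phi\|_\infty\le C(\eps^\alpha+s\eps^{-\kappa})$.
Choosing $\eps^{\alpha+\kappa}=s$ shows that $\phi$ is bounded in $C^\beta$ for every
\[
\beta<\frac{2\alpha}{\alpha+\kappa}=\frac{2n\alpha}{2n-2+\alpha}.
\]
For $\alpha<1$ this number is larger than $\frac{2n}{2n-1}\alpha$. After finitely many
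repetitions of Steps 3 and 4, $\phi_t$ is bounded in $C^\beta$ for some $\beta>1$.

Now $\rho_t\nabla\phi_t$ is bounded in a H\"older space, so \eqref{duhamel} bounds
$\log\rho_t$ in $C^1$. By the theorem of Chen and He \cite{CH}, a bound on $\log\rho$ in
$W^{1,p}$ with $p>2n$ gives a bound on $\Delta_\omega\phi$ (this is trivial for $n=1$).
With a bounded Laplacian and a H\"older right hand side, $\phi$ is bounded in
$C^{2,\beta}$ for some $\beta>0$ \cite{Wa}. Alternating the Schauder estimates and
\eqref{duhamel} gives all the higher bounds.

Finally, if $H(\mu_t)$ is bounded, every limit point of $\phi_t$ has the form
$\phi_\mu$ with $H(\mu)<\infty$. So its Lelong numbers vanish. \qed

\subsection{Global existence: proof of Theorem \ref{thm:pde}(2)}

By Zhang's theorem \cite{Zh}, if $0<\gamma'<\delta(L)$ then
$\int e^{-\gamma'(\phi-\cE(\phi))}dV$ is bounded over all K\"ahler potentials $\phi$.
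The entropy inequality turns this into
\begin{equation}\label{zhang}
H\ge\gamma'E-C_{\gamma'} .
\end{equation}
If $\gamma<\delta(L)$, take $\gamma'>\gamma$. Then $F\ge(1-\gamma/\gamma')H-C$. Since
$F(\mu_t)$ decreases, the entropy is bounded and part (1) applies.

Let $\gamma=\delta(L)$, and suppose that $T_*<\infty$. The idea is that a fixed fraction
of the mass cannot concentrate in finite time. Write $dV=e^{-f}dV_g$. The density
$\tilde\rho$ of $\mu_t$ with respect to $dV_g$ solves
\[
\partial_t\tilde\rho=\Delta_g\tilde\rho+\nabla\tilde\rho\cdot\nabla(\gamma\phi+f)
+\tilde\rho\,\Delta_g(\gamma\phi+f),
\]
and $\Delta_g(\gamma\phi+f)\ge-C$. By the minimum principle,
$\tilde\rho_t\ge ce^{-Ct}$. So there is $s_0\in(0,1)$ such that
$\mu_t=s_0\nu_t+(1-s_0)\MA(0)$ for all $t<T_*$, where $\nu_t$ is a smooth positive
probability measure.

For such a measure $\nu$, set $e(s):=E(s\nu+(1-s)\MA(0))$, and let $u_s$ be the
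corresponding potential. In terms of Aubin's functionals,
\[
se'(s)=\la\MA(0)-\MA(u_s),u_s\ra=I(u_s),\qquad e(s)=(I-J)(u_s).
\]
The standard inequality $J\ge I/(n+1)$ gives $se'\ge(1+1/n)e$. Hence
$e(s)\le s^{1+1/n}e(1)$. Since $\mu_t\ge s_0\nu_t$, we also have
$H(\mu_t)\ge s_0H(\nu_t)-C$. With \eqref{zhang} this yields
\[
H(\mu_t)\ge s_0\gamma'E(\nu_t)-C\ge s_0^{-1/n}\gamma'E(\mu_t)-C .
\]
Choose $\gamma'<\delta(L)$ with $s_0^{-1/n}\gamma'>\gamma$. As before, $H(\mu_t)$ is
then bounded, which contradicts part (1). \qed

\subsection{A virial identity: proof of Theorems \ref{thm:pde}(3) and
\ref{thm:fano}(1)}

Let $V=\nabla\theta$ be a real holomorphic vector field. Write
$\mathcal L_V\omega=dd^cm_V$ with $\la\MA(0),m_V\ra=0$. Differentiating the cocycle
identity for $\cE$ along the flow of $V$ gives the well-known formula
$\la\MA(\phi),V\phi+m_V\ra=0$, valid for every K\"ahler potential $\phi$. Therefore
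\begin{equation}\label{virial}
\frac d{dt}\la\mu_t,\theta\ra=-\la\mu_t,V\xi_t\ra=\la\mu_t,b_V\ra,
\qquad b_V:=\dv V+\gamma m_V .
\end{equation}

In the Fano setting $\omega$ is the Ricci form of $dV$, so $dd^cb_V=0$. The constant
$b_V$ equals $-\la\MA(0),V\log(\MA(0)/dV)\ra$, which is the Futaki invariant of $V$ up
to normalization. If it is non-zero, the bounded quantity $\la\mu_t,\theta\ra$ changes
linearly in time, and so $T_*<\infty$. If $X$ is K-semistable, then $\delta(-K_X)\ge1$
\cite{FO,BJ} and Theorem \ref{thm:pde}(2) applies. This proves Theorem
\ref{thm:fano}(1).

Now let $X$ be toric. For a toric prime divisor $D$, let $l_D$ be the primitive affine
function on the moment polytope of $L$ that vanishes on the facet of $D$ and is
positive inside. Let $S_D$ be its mean value. By \cite[Section 7]{BJ},
$\delta(L)=\min_D1/S_D$. So $\gamma S_D>1$ for some $D$.

Let $V$ generate the real one-parameter group which is $z\mapsto e^sz$ in a toric
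coordinate $z$ vanishing on $D$. Since $g$ is invariant, $V=\nabla\theta$, where
$\theta\ge0$ vanishes exactly on $D$. On $D$ we have $\dv V=2$. If $\omega$ is
invariant, then $m_V$ is the pull-back of $2(l_D-S_D)$. Replacing $\omega$ by
$\omega+dd^cu$ adds $Vu$ to $m_V$, and $Vu$ vanishes on $D$. In all cases, then,
$b_V=2(1-\gamma S_D)<0$ on $D$. By compactness $b_V\le-c+C\theta$ on $X$. If
$\la\mu_0,\theta\ra<c/C$, then \eqref{virial} would make $\la\mu_t,\theta\ra$ negative
in finite time. Hence $T_*<\infty$. \qed

\subsection{Convergence of the flow: proof of Theorem \ref{thm:fano}(2)}

If $\mu_t$ converges smoothly to a volume form, then \eqref{diss} shows that $\xi$ is
constant in the limit. This is the K\"ahler-Einstein equation, and $X$ is K-polystable
by \cite{Be4}.

Conversely, let $X$ be K-polystable. It then admits a K\"ahler-Einstein metric
\cite{CDS,Ti2}. We use three standard consequences.
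\begin{itemize}
\item The group $\Aut_0(X)$ is the complexification of the maximal compact subgroup $K$
that preserves $g$. So every element has the form $\exp(\nabla\theta)\circ\sigma$ with
$\sigma\in K$ and $\theta\in\mathfrak p$. Here $\mathfrak p$ is the space of mean zero
$g$-Hamiltonians of $K$.
\item The K\"ahler-Einstein volume forms make up a single orbit of $\Aut_0(X)$, of
dimension $\dim\mathfrak p$ \cite{BM}.
\item The functional $F$ is invariant under $\Aut_0(X)$, and
$F(\mu)\ge c\inf_\sigma E(\sigma_*\mu)-C$, where $\sigma$ ranges over $\Aut_0(X)$
\cite{DR}.
\end{itemize}
Since $H=F+E$ and $F(\mu_t)\le F(\mu_0)$, we can write
\[
\mu_t=\exp(\nabla\theta_t)_*\nu_t,\qquad\theta_t\in\mathfrak p,\qquad H(\nu_t)\le C .
\]
The Futaki invariant vanishes. By \eqref{virial}, the moments $\la\mu_t,\theta\ra$ with
$\theta\in\mathfrak p$ are therefore conserved. They break the symmetry, much as the
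moment map constraint does in the static theory of \cite{ABS}.

We claim that $\theta_t$ is bounded. If not, then along some sequence of times
$|\theta_t|\to\infty$, $\hat\theta_t:=\theta_t/|\theta_t|\to\theta$ and $\nu_t\to\nu$,
with $H(\nu)<\infty$. A function increases along its own gradient flow. So, for fixed
$s$ and $|\theta_t|\ge s$,
\[
\la\mu_0,\hat\theta_t\ra=\la\mu_t,\hat\theta_t\ra
\ge\la\nu_t,\hat\theta_t\circ\exp(s\nabla\hat\theta_t)\ra .
\]
In the limit, $\la\mu_0,\theta\ra\ge\la\nu,\theta\circ\exp(s\nabla\theta)\ra$. The
function $\theta$ is a Morse-Bott function with even indices, so almost every point
flows to its maximum set. Letting $s\to\infty$ gives $\la\mu_0,\theta\ra\ge\max\theta$.
This is impossible, because $\theta$ is not constant and $\mu_0$ has full support.

It follows that $H(\mu_t)$ is bounded. By Theorem \ref{thm:pde}(1), the trajectory is
global and precompact among smooth volume forms. Its set of limit points is compact and
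connected. By \eqref{diss} it consists of K\"ahler-Einstein volume forms, and they all
have the same moments.

Consider the moments as a map from the orbit of K\"ahler-Einstein volume forms to
$\mathfrak p^*$. Its derivative at $\mu$, along the flow of $\nabla\theta$, is
$\theta'\mapsto\int\nabla\theta\cdot\nabla\theta'\,d\mu$. This pairing is positive
definite and the dimensions agree, so the map is a local diffeomorphism. Its fibres are
therefore countable. A countable connected metric space is a point, and so $\mu_t$
converges. \qed

\subsection{Exponentially long times: proof of Theorem \ref{thm:fano}(3)}

Now $\Aut_0(X)$ is trivial. By part (2), $\mu_t$ converges to the K\"ahler-Einstein
volume form $\mu_*$, which is the unique minimizer of $F$ \cite{BBEGZ}. Put
$F_*:=F(\mu_*)$. Take $\cU$ from Proposition \ref{prop:laplace} for the compact set
$\{\mu_t:t\ge0\}\cup\{\mu_*\}$, and consider the reflected process of Section
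\ref{sec:conclusion}. Let $\eps$ be so small that $\cU$ contains the closed
$3\eps$-neighbourhood of this compact set.

On $\overline\cU$ we have $F\ge H/2-C$, so the sublevel sets of $F$ in $\overline\cU$
are compact. Hence there is $c>0$ such that $F\ge F_*+3c$ at all points of
$\overline\cU$ with $d(\cdot,\mu_*)\ge\eps/2$. Apply \eqref{laplace} to a function
$\Phi(\mu)$ with values in $[0,3c]$, equal to $0$ where $d(\mu,\mu_*)\le\eps/2$ and to
$3c$ where $d(\mu,\mu_*)\ge\eps$. This gives
\[
\pi_N(O)\le e^{-N(F_*+o(1))},\qquad
\pi_N\big(O\cap\{d(\delta_N,\mu_*)\ge\eps\}\big)\le e^{-N(F_*+3c+o(1))}.
\]
Let $B$ be the set of paths with $d(\delta_N(s),\mu_*)>2\eps$ for some $s\le e^{cN}$.
Divide this time interval into steps of a small fixed length $\tau$. By stationarity
and \eqref{lz}, $\PP_\pi(B)\le e^{-N(F_*+c)}$ for large $N$.

The law $\PP_T$ of the path after time $T$ has entropy $NF_N(f_T)$ relative to
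$\PP_\pi$. The entropy inequality for the function $cN1_B$, together with
\eqref{marginal}, gives
\[
cN\,\PP_T(B)\le NF_N(f_T)+\log\big(\pi_N(O)+e^{cN}\PP_\pi(B)\big)
\le N\big(F(\mu_T)-F_*+o(1)\big).
\]
Take $T$ so large that $d(\mu_t,\mu_*)\le\eps$ for $t\ge T$, and use Section
\ref{sec:conclusion} on $[0,T]$. We obtain
\[
\limsup_{N\to\infty}\PP\Big(\sup_{t\le e^{cN}}d(\delta_N(t),\mu_t)>3\eps\Big)
\le\frac{F(\mu_T)-F_*}c .
\]
The constant $c$ does not depend on $T$, and the right hand side tends to $0$ as
$T\to\infty$. On the complementary event the path stays in a compact subset of $O$, so
the conclusion passes to the original process. Since $\eps$ can be taken arbitrarily
small, the theorem follows. \qed

\section{Outlook}\label{sec:four}

\subsection{Unstable manifolds}
We have proved finite time blow-up only in the presence of a holomorphic vector field.
If a Fano manifold has no K\"ahler-Einstein metric, Theorem \ref{thm:pde}(1) and
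\eqref{diss} show that every solution develops positive Lelong numbers along a sequence
of times. We do not know whether this happens in finite time on every K-unstable
manifold. If it does, K-semistability is equivalent to global existence for
\eqref{pde}. We also do not know whether the symmetry assumption in Theorem
\ref{thm:fano}(2) can be removed.

\subsection{The microscopic picture}
Theorem \ref{thm:chaos} shows that the particles do not collapse before $T_*$, with
probability tending to one. For $n\ge2$ it remains to decide whether $\zeta_N$
converges to $T_*$. Our static estimates rely on compactness, and they give no rate of
convergence in $N$. Initial data that are not smooth and positive are not covered.

\end{document}
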